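\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}\newtheorem{remark}[Lemma]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\str}{str}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\wt}{\widetilde}

\title{Pseudo-isotopies of $3$--manifolds and of aspherical $4$--manifolds}
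\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a compact, connected, oriented $3$--manifold. We bound the rank of the map $\pi_0\Diff_{PI}(I\times Y)\to\pi_0\Homeo_{PI}(I\times Y)$ from below by the dimension of a space of theta graphs labelled by $\pi_1(Y)$. The bound is infinite if $\pi_1(Y)$ is infinite, which recovers a theorem of Lin--Xie--Zhang, and it is positive as soon as $\pi_1(Y)$ has six elements. We also prove the infinite rank statement for every compact, oriented, aspherical smooth $4$--manifold that is not contractible, and show that its smooth and topological Torelli groups have infinite first Betti number. Both results come from an integral over pairs of points that is invariant under topological isotopy.
\end{abstract}

\maketitle

\section{Introduction}

Manifolds are smooth, connected and oriented, and $I=[0,1]$. For a compact manifold $X$, let $\Diff_\partial(X)$ and $\Homeo_\partial(X)$ consist of the automorphisms supported in the interior. The subgroups $\Diff_{PI}(X)$ and $\Homeo_{PI}(X)$ consist of those that are smoothly, respectively topologically, pseudo-isotopic to the identity. We write $\Homeo(X,A)$ for the homeomorphisms fixing $A$ pointwise.

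Lin, Xie and Zhang \cite{LXZ} proved that $\pi_0\Diff_{PI}(I\times Y)\to\pi_0\Homeo_{PI}(I\times Y)$ has infinite rank for every compact $3$--manifold $Y$ with infinite fundamental group. We go beyond this in two directions: to finite fundamental groups, and to $4$--manifolds that are not products.

For a group $\pi$, let $\cA(\pi)$ be the quotient of $\Lambda^3\bR[\pi]$ by the relations
\[
g_0\wedge g_1\wedge g_2=ag_0b\wedge ag_1b\wedge ag_2b=g_0^{-1}\wedge g_1^{-1}\wedge g_2^{-1}\qquad(a,b,g_i\in\pi).
\]

\begin{alphthm}\label{thmA}
Suppose $Y$ is a compact $3$--manifold, possibly with boundary. Then the image of
\[
\pi_0\Diff_{PI}(I\times Y)\to\pi_0\Homeo_{PI}(I\times Y)\to\pi_0\Homeo(I\times Y,I\times\partial Y)
\]
has rank at least $\dim\cA(\pi_1Y)$. This dimension is infinite if $\pi_1(Y)$ is infinite, and it is positive whenever $\pi_1(Y)$ has at least six elements.
\end{alphthm}

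Let $C(X)$ be the smooth or topological concordance group of $X$. The composite in Theorem \ref{thmA} factors through $\pi_0C(Y)$, and $\pi_0C(I\times Y)$ surjects onto the abelian group $\pi_0\Diff_{PI}(I\times Y)$ or $\pi_0\Homeo_{PI}(I\times Y)$. This gives the following corollary.

\begin{Corollary}
In both categories, $\pi_0C(Y)$ contains a free abelian group of rank $\dim\cA(\pi_1Y)$, and $\pi_0C(I\times Y)$ has an abelian quotient of at least this rank. Both groups are infinite if $|\pi_1(Y)|\ge6$.
\end{Corollary}

\begin{remark}
For spherical $Y$, Ohta--Watanabe \cite{OW} obtained bounds of this kind in the smooth category. They computed that $\dim\cA(\bZ/n)$ is the integer nearest to $(n-3)^2/12$, and that the dimension is $27$ for the Poincar\'e sphere. By Theorem \ref{thmA}, these ranks persist in the topological category. Galvin--Nonino \cite{GN} found nontrivial elements of $\pi_0\Homeo_{PI}(S^1\times Y)$ for many spherical $Y$, including $L(p,q)$ with $p\ge3$, but not for the Poincar\'e sphere.
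\end{remark}

Our second result concerns aspherical manifolds. The \emph{Torelli groups} $\cT^{\rm diff}(X)\subset\pi_0\Diff_\partial(X)$ and $\cT^{\rm top}(X)\subset\pi_0\Homeo_\partial(X)$ consist of the classes homotopic to the identity relative to $\partial X$.

\begin{alphthm}\label{thmB}
Suppose $X$ is a compact aspherical $4$--manifold, possibly with boundary, that is not contractible.
\begin{enumerate}
\item The group $\pi_0\Diff_{PI}(X)$ contains a free abelian group of infinite rank that injects into $\pi_0\Homeo_\partial(X)$.
\item If $\Gamma$ is $\pi_0\Diff_{PI}(X)$, $\pi_0\Homeo_{PI}(X)$, $\cT^{\rm diff}(X)$ or $\cT^{\rm top}(X)$, then $H_1(\Gamma;\bQ)$ is infinite dimensional. In particular, $\Gamma$ is not finitely generated.
\end{enumerate}
\end{alphthm}

\begin{remark}
Budney--Gabai \cite{BG19,BG25} treated $S^1\times D^3$ and closed hyperbolic manifolds; see also Watanabe \cite{Wat} for the smooth category. Niu \cite{Niu} recently extended their result to closed negatively curved manifolds. Part (1) for $I\times Y$ and $S^1\times Y$ is in \cite{LXZ}. Theorem \ref{thmB} needs no curvature condition and no product structure. It applies, for example, to all aspherical surface bundles over surfaces. Cha \cite{Cha} has complementary results for manifolds containing a disk with a dual sphere in the boundary, which are never aspherical.
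\end{remark}

\begin{remark}
The group $\pi_0\Homeo_{PI}(X)$ is trivial for simply connected $X$ \cite{Qui,GGHKP}, so contractible manifolds must be excluded from Theorem \ref{thmB}. Theorem \ref{thmA} says nothing when $\pi_1(Y)$ has order $2$, $3$, $4$ or $5$, since $\cA(\pi_1Y)=0$ in those cases. We do not treat non-orientable manifolds.
\end{remark}

Here is an outline of the proofs. In Part 1, we attach a number $\Theta$ to a homotopy from the identity to a smooth map with small point preimages, equipped with an auxiliary form. Close smooth approximations of homeomorphisms have small point preimages, and this makes $\Theta$ a topological invariant. For each generator $T$ of $\cA(\pi)$, we construct a diffeomorphism $f_T$ and compute its invariant. The definition of $\Theta$ requires a functional on $\cA(\pi)$ for which a certain obstruction vanishes. In Part 2, we show that it always vanishes on $I\times Y$. In Part 3, we express the obstruction on an aspherical manifold as a trace over the group ring of a centralizer. Congruences modulo primes then show that it vanishes for enough functionals.

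The invariant is a variant of the equivariant theta invariant of Lescop \cite{Les} and Watanabe \cite{Wat}. The maps $f_T$ are modelled on Watanabe's graph surgeries and Budney--Gabai's barbells, and the computation follows the cut-and-paste method of Kuperberg--Thurston \cite{KT}. The idea of reaching homeomorphisms by ignoring collisions with trivial label comes from \cite{BG25}. The traces of Part 3 are of the kind studied by Geoghegan--Nicas \cite{GeN}, and the use of $p$th powers on them is adapted from Bass \cite{Bass}.

\part{An invariant of paths of maps}

Throughout Part 1, $X$ is a $4$--manifold without boundary, with a complete metric of injectivity radius greater than $10$. A compact manifold is brought into this form by attaching a cylindrical end and rescaling; its self-maps are extended by the identity. Let $\pi=\pi_1(X)$, and let $\wt X$ be the universal cover.

\section{Paths and propagators}

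\subsection{Twisted forms}
Let $P=(\wt X\times\wt X)/\pi$, a covering space of $X^2$. Let $L$ be the real local system on $X^2$ whose fibers have the fibers of $P$ as bases. Compactly supported $L$--valued forms on $X^2$ are the same as compactly supported forms on $P$. We multiply $\Lambda^*L$--valued forms by wedging both the forms and the coefficients, without further signs. For an $L$--valued $3$--form $\kappa$, this gives $d(\kappa^n)=n\,d\kappa\,\kappa^{n-1}$.

Given $x,y\in\wt X$, label the point $[gx,y]\in P$ by $g\in\pi$. A change of lifts multiplies the labels on the left and right, and the involution $\iota[x,y]=[y,x]$ inverts them. So a linear functional $\phi$ on $\cA(\pi)$ defines an $\iota$--invariant flat functional on $\Lambda^3L$. We call $\phi$ a \emph{weight}, and also view it as an alternating function of triples in $\pi$.

For $r\le1$, let $N_r=\{[x,y]\in P: d(x,y)<r\}$. This is an open disk bundle over $X$. It projects injectively to $X^2$, with image denoted by $O_r$, and so it defines a flat section $e$ of $L$ over $O_1$. A form on $P$ is \emph{$r$--thin} if it is supported in $N_r$, and \emph{thin} if it is $1$--thin. Thin forms are multiples of $e$, so the product of two of them is zero. A \emph{Thom form} is a closed thin $4$--form with integral $1$ on the fibers of $N_1\to X$. Two $r$--thin Thom forms differ by the differential of an $r$--thin form.

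\begin{Definition}
Let $\tau$ be a Thom form. A \emph{primitive} for a weight $\phi$ is a $3$--form $\omega$ on $X^2$, with values in $(\Lambda^2L)^*$, such that
\begin{equation}\label{eq_prim}
\langle d\omega,v\rangle=\phi(\tau v)\quad(v\in\Lambda^2L),\qquad
\langle\omega,e\wedge L\rangle=0\ \text{ over }O_1.
\end{equation}
The weight is \emph{admissible} if it has a primitive.
\end{Definition}

If $\eta$ is a thin $3$--form, then $\omega+\phi(\eta\,\cdot)$ is a primitive with respect to $\tau+d\eta$. So admissibility does not depend on $\tau$.

For a form $\beta$ on a product with $[0,1]$, let $\beta_s$ be its restriction to the slice at $s$, and put $\cI\beta=\int_0^s(\partial_s\lrcorner\,\beta)\,ds$. Then $d\cI\beta+\cI d\beta=\beta-\beta_0$. When concatenating, we reparametrize so that everything is stationary near the ends.

\subsection{The invariant}
Let $B$ be $[0,1]$ or $[0,1]^2$, with first coordinate $s$. A \emph{family} is a smooth family of maps $h_b:X\to X$, $b\in B$, equal to the identity when $s=0$ and outside a fixed compact set. It lifts to equivariant maps $\wt h_b$ starting at the identity. We write $H$ for the maps $X^2\times B\to X^2$ and $P\times B\to P$ induced by $\wt h_b\times\wt h_b$. The second is proper and identifies $H^*L$ with $L$. For thin $\tau$, the form $H^*\tau-\tau$ has compact support.

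Call $h_b$ \emph{$r$--narrow} if $\wt h_b(x)=\wt h_b(y)$ implies $d(x,y)<r$. This condition is $C^0$--open, and homeomorphisms satisfy it for every $r$. A family that is $1$--narrow wherever $s=1$ is called a \emph{path} if $B=[0,1]$, and a \emph{homotopy of paths} if $B=[0,1]^2$. For such a family and all small $\rho$, compactness gives
\[
H_b(N_\rho)\subset N_1\ \text{ for all }b,\qquad H_b^{-1}(N_\rho)\subset N_1\ \text{ when }s=1.
\]
We always take $\tau$ to be $\rho$--thin, where $\rho$ is chosen sufficiently small after the finitely many families under discussion have been fixed.

\begin{Definition}
A \emph{propagator} for $h$ is a compactly supported $L$--valued $3$--form $\kappa$ on $X^2\times B$ such that $d\kappa=H^*\tau-\tau$, $\kappa_0=0$, and $\kappa_1$ is thin.
\end{Definition}

Fix an admissible weight $\phi$ with primitive $\omega$, and put $\xi=\cI\kappa$. Over $O_\rho$ we have $H^*e=e$, and therefore
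\begin{equation}\label{eq_near}
d\kappa\equiv0,\quad d\xi\equiv\kappa\pmod e,\qquad\langle H^*\omega,e\wedge L\rangle=0\qquad\text{over }O_\rho.
\end{equation}
Define a compactly supported $9$--form by
\begin{equation}\label{eq_Xi}
\Xi=\tfrac16\phi(\kappa^3)-\tfrac12\langle H^*\omega,\kappa^2\rangle+\tfrac12\phi(\tau\,\xi\,\kappa).
\end{equation}
For a path $h$, identify $X$ with the diagonal of $X^2$, and set
\[
\Theta(h,\kappa)=\int_{X^2\times[0,1]}\Xi\in\bR,\qquad\lambda(h,\kappa)=[\xi_1|_X]\in H^2_c(X;L/\bR e).
\]

\begin{Lemma}\label{lem_inv}
\begin{enumerate}
\item If the paths $h$ and $h'$ are homotopic and $\kappa$ is a propagator for $h$, then $h'$ has a propagator with the same values of $\Theta$ and $\lambda$.
\item Suppose $\mu$ has compact support, $\mu_0=0$, and $\mu_1$ is thin. Then replacing $\kappa$ by $\kappa+d\mu$ changes neither $\Theta$ nor $\lambda$.
\end{enumerate}
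\end{Lemma}

\begin{proof}
Consider a propagator over the square, with coordinates $(s,u)$. By \eqref{eq_prim} and \eqref{eq_near}, we have $\langle H^*\omega,d\kappa\,\kappa\rangle=0$ and $d(\tau\xi\kappa)=\tau\kappa^2$. Hence
\[
2\,d\Xi=\phi\big((H^*\tau-\tau)\kappa^2\big)-\phi(H^*\tau\,\kappa^2)+\phi(\tau\kappa^2)=0.
\]
The form $\Xi$ vanishes on the sides $s=0,1$, where $\kappa$ is thin. By Stokes' theorem, $\Theta$ has the same value at $u=0$ and $u=1$. So does $\lambda$, because $\xi$ is closed modulo $e$ over the diagonal on the side $s=1$.

For (1), apply this to $\kappa+\int_0^u(\partial_u\lrcorner\,H^*\tau)\,du$. For (2), apply it to $\kappa+d(u\mu)$.
\end{proof}

\subsection{Concatenation}
We need one identity in a slightly wider setting. Suppose $H_s(N_\delta)\subset N_1$ for all $s$, where $H_0$ need not be the identity. Suppose $d\kappa=H^*\tau-\sigma$ with $\sigma$ a $\delta$--thin form, that $\kappa_0,\kappa_1$ are thin, and that $\xi=\cI\kappa$ has compact support. Let $\Xi(\kappa,\sigma)$ be \eqref{eq_Xi} with $\sigma$ in place of $\tau$ in the last term. Then \eqref{eq_near} holds over $O_\delta$. So for a $\delta$--thin $3$--form $\eta$ on $X^2$,
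\begin{equation}\label{eq_change}
\Xi(\kappa-\eta,\sigma+d\eta)-\Xi(\kappa,\sigma)=\tfrac12\phi(d\eta\,\xi\kappa-\eta\kappa^2)=\tfrac12\,d\,\phi(\eta\,\xi\kappa).
\end{equation}
The integral of this form is zero, because $\eta\xi\kappa$ vanishes at $s=0,1$.

For paths $h,h'$, let $h*h'$ be $h$ followed by $h'_s\circ h_1$.

\begin{Lemma}\label{lem_concat}
Suppose there are $\delta,\delta'<1$ such that $h_1$ is $\delta$--narrow, $h'_1$ is $\delta'$--narrow, $H'_sH_1(N_\delta)\subset N_1$ for all $s$, and $H_1^{-1}(N_{\delta'})\subset N_1$. Let $\kappa,\kappa'$ be propagators with invariants $(\lambda,\Theta)$ and $(\lambda',\Theta')$. Then $h*h'$ has a propagator with invariants
\[
\big(\lambda+\lambda',\ \Theta+\Theta'+\mathcal B_\phi(\lambda,\lambda')\big),\qquad
\mathcal B_\phi(\lambda,\lambda')=\pm\tfrac12\int_X\phi(e\,\lambda\,\lambda'),
\]
where the sign is universal.
\end{Lemma}

The hypothesis always holds if $h_1$ and $h'_1$ are diffeomorphisms.

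\begin{proof}
The maps $H^*_c(N_r)\to H^*_c(N_1)$ are isomorphisms. So by Lemma \ref{lem_inv}(2) we may assume that $\kappa_1$ is $\delta$--thin and $\kappa'_1$ is $\delta'$--thin. Take $\kappa$ followed by $H_1^*\kappa'+\kappa_1$. On the second half, its form $\xi$ is $H_1^*\xi'+\xi_1$. Since $h_1$ is properly homotopic to the identity, $h_1^*\lambda'=\lambda'$, and the first formula follows.

If the summand $\xi_1$ is omitted, then \eqref{eq_change} with $\eta=\kappa_1$ shows that the second half contributes $\int H_1^*\Xi'$. This equals $\Theta'$, as $H_1$ has degree one. The summand $\xi_1$ contributes $\pm\frac12\int_{X^2}\phi(\tau\,\xi_1\,H_1^*\xi'_1)$. Both $\xi_1$ and $H_1^*\xi'_1$ are closed modulo $e$ over $O_\rho$, so this is $\mathcal B_\phi(\lambda,\lambda')$.
\end{proof}

\section{Diffeomorphisms associated with triples}

\subsection{The model}
Let $V=(S^1\times D^3)\natural(S^2\times D^2)\natural(S^2\times D^2)$, with core circle $S_0$ and core spheres $S_1,S_2$. For part (2) of the next lemma, compare \cite[Proposition 2.6]{BG25}.

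\begin{Lemma}\label{lem_model}
There exist $\psi\in\Diff_\partial(V)$ and closed forms $a_0,a_1,a_2$, representing the basis dual to $S_0,S_1,S_2$, with the following properties.
\begin{enumerate}
\item For each $c\in\bZ$, there are forms $m_i$ on $V\times I$, vanishing near $V\times\{0\}\cup\partial V\times I$, such that $\hat a_i=a_i+dm_i$ restricts to $(\psi^c)^*a_i$ at $s=1$, and $\int_{V\times I}\hat a_0\hat a_1\hat a_2=\pm c$.
\item If $V$ is embedded in the interior of a $4$--manifold so that $S_1$ bounds an embedded $3$--ball, then the extension of $\psi$ is smoothly pseudo-isotopic to the identity.
\end{enumerate}
\end{Lemma}

\begin{proof}
View $V$ as the exterior of a boundary-parallel arc $\ell$ in $V'=(S^1\times D^3)\natural(S^2\times D^2)$, with meridian $S_1$. Let $A\cong\ell\times D^3$ be a slightly larger tube than the one removed. We have $\pi_2(V')=\bZ[t^{\pm1}]S_2$. By general position, there is a loop of embedded arcs, based at $\ell$ and fixed near the endpoints, that sweeps out $(t-1)S_2$. Since $w_2(V')=0$, it lifts to a loop of framed arcs. Isotopy extension gives $\Psi_s\in\Diff_\partial(V')$ with $\Psi_0=\id$ and $\Psi_1|_A=\id$. Put $\psi=\Psi_1|_V$.

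Choose $a_0,a_2$ on $V'$ with supports disjoint from each other and from $A$. Let $\upsilon$ be a Thom form of $\ell$ supported in $V'\setminus V$. Choose $a_1$ on $V'$ with $da_1=\upsilon$ and $\int_{S_2}a_1=0$.

(1) Replace $\Psi_s$ by $\Psi_s^c$, which sweeps out $c(t-1)S_2$, and view it as a map $\Psi:V'\times I\to V'$. For $j=0,2$, the restriction of $\Psi^*a_j$ to $A\times I$ defines a class in $H^*(\ell\times I,\partial)$. This class is zero, since the swept sphere is null-homologous. So there is a form $b_j$, supported in the interior of $V'\times I$, such that $\hat a_j=\Psi^*a_j-db_j$ vanishes on $A\times I$.

The form $\upsilon-\Psi^*\upsilon$ is supported in the interior, and for the same reason it pairs to zero with the generator $\Psi^*a_2$ of $H^2(V'\times I)$. So it equals $db_1$ with $b_1$ supported in the interior. Put $\hat a_1=\Psi^*a_1+b_1$. Then $\hat a_1-a_1$ is closed, and
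\[
2\int(\hat a_1-a_1)\upsilon=\int d(\hat a_1^2-a_1^2)=\pm\int_{V'}(\Psi_1^*a_1^2-a_1^2)=0.
\]
Hence, after changing $b_1$ by an exact form, $\hat a_1=a_1$ on $A\times I$. On $V\times I$, put $m_i=\cI\hat a_i$.

Since $a_0a_2=0$, we have $\hat a_0\hat a_2=d(\hat a_0b_2-b_0\Psi^*a_2)$. Stokes' theorem on $V'\times I$ gives
\[
\int\hat a_0\hat a_1\hat a_2=\pm\int_{\ell\times I}b_0\Psi^*a_2.
\]
On the universal cover of $V'$, write $a_0=du$, with $u=0$ on a lift of $A$. The last integral is the period of the closed form $ua_2$ on $c(t-1)S_2$, which is $c$.

(2) Let $\Psi_s$ be stationary near $s=0$ and for $s\ge\frac13$. The map $(x,s)\mapsto(\Psi_s(x),s)$ is supported in $E=(V\times I)\cup(V'\times[0,\frac12])$. It is the identity near $\partial E$, except on $V\times\{1\}$, where it is $\psi$. The manifold $E$ is $V\times I$ with a $3$--handle attached along a parallel copy of $S_1$. Let $X$ be the ambient manifold, and place $V\times I$ in $X\times[-1,1]$. The attaching sphere bounds a disk in the complement: push it into $X\times(-1,0)$ and cap it off with a $3$--ball. Since $\pi_2SO(2)=0$, the embedding extends over $E$. Extending the map by the identity gives the pseudo-isotopy.
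\end{proof}

\subsection{The diffeomorphisms $f_T$}
Let $T=(1,g_1,g_2)$ be a triple of distinct elements of $\pi$. In a ball $D\subset X$, let $S_1,S_2$ be the boundaries of two disjoint $3$--balls. Plumb two bands along their meridians to obtain a punctured torus $\Sigma\subset D\setminus(S_1\cup S_2)$, and let $S_0=\partial\Sigma$. The circle $S_0$ has linking number zero with $S_1$ and with $S_2$.

Join $S_0$ to $S_1$ and to $S_2$ by arcs in $X$. A regular neighborhood of the union is a copy of $V$, and its inclusion in $X$ is null-homotopic. Fix a lift $\wt V$, with cores $\wt S_i$. We choose the arcs so that $\wt S_0$, $g_1\wt S_1$ and $g_2\wt S_2$ lie in the same lift of $D$. Let $f_T$ be the extension of $\psi$ by the identity. It is pseudo-isotopic to the identity by Lemma \ref{lem_model}(2).

The construction takes place in a regular neighborhood of a graph, whose removal does not change $\pi$. So for countably many triples we may give the $f_T$ disjoint supports, and then they commute.

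\begin{Proposition}\label{prop_value}
For each $c\in\bZ$, there is a path $h$ ending at $f_T^c$ with the following property. For every sufficiently thin Thom form, $h$ has a propagator $\kappa$ with $\lambda(h,\kappa)=0$ and
\[
\Theta(h,\kappa)=\pm2c\,\phi(T)
\]
for all admissible $\phi$ and all primitives $\omega$.
\end{Proposition}

\begin{proof}
Write $f=f_T^c$. Let $F=f\times f$ act on $P$ through the lift of $f$ supported over $V$. Choose regular neighborhoods $V\subset V_1\subset\dots\subset V_5$, each in the interior of the next. Over $V_5\times X$, the chosen lift identifies $P$ with $V_5\times\wt X$. Over $V_5\times V_5$ the system $L$ is trivial, and $\wt V_5\times\wt V_5$ defines a section $e_V$.

By homotopy extension, there is a family $q_s$ such that $q=q_1$ is constant on $V_5$. Write $Q_s=q_s\times q_s$. The path $h$ has three pieces: $q_s$, then the constant family $q=q\circ f$, then $q_{1-s}\circ f$. Fix $\delta$ with $Q_s(N_{2\delta})\subset N_1$, small compared with the distances between the boundaries of the neighborhoods and between the lifts of $V_5$. Then $e_V=e$ over $O_{2\delta}\cap(V_5\times V_5)$. Finally, let $\rho$ be much smaller than $\delta$.

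\smallskip\noindent\emph{Step 1: the first piece.}
Start with $\kappa^{\rm I}=\cI(Q^*\tau)$, which is a multiple of $e$ over $O_{2\delta}$. Let $\kappa^q$ be its restriction to $s=1$. By adding $d(s\mu)$ to $\kappa^{\rm I}$, we may add $d\mu$ to $\kappa^q$. We will do so only for compactly supported $\mu$ that are multiples of $e$ over $O_\delta$.

Integration in the first variable gives compactly supported forms $\theta_i=\int_{S_i}\kappa^q$ on $\wt X$. Since $q$ is constant on $S_i$, we have $d\theta_i=\pm\int_{S_i}\tau$. This form is Poincar\'e dual to $\pm\wt S_i$ in the $\rho$--neighborhood of $\wt S_i$. We claim that we can arrange the following.
\begin{enumerate}
\item[(a)] Over $V_3\times V_3$, the form $\kappa^q$ is a multiple of $e_V$. In particular, $\theta_i$ vanishes on $g\wt V_3$ for $g\ne1$.
\item[(b)] Over $V\times(X\setminus V_2)$, we have $\kappa^q=\theta_*+\sum a_i\theta_i$, where $\theta_*$ is pulled back from the second factor. The same holds for $\iota^*\kappa^q$, with $\theta'_i=\int_{S_i}\iota^*\kappa^q$ in place of $\theta_i$.
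\end{enumerate}

For (a), consider a component of $\kappa^q$ over $V_5\times V_5$ other than that of $e_V$. Only finitely many are non-zero, and each is closed. Its periods are of the form $\int_{g\wt S_j}\theta_i$. Since $g\wt S_j$ bounds in a lift of $D$, each period is zero or a linking number of $S_0$ with $S_1$ or $S_2$. So the component is exact, say $d\mu$. The form $\mu$ is closed on the disk bundle $\overline O_\delta\cap(V_4\times X)$, and $H^2(V_5\times V_5)$ surjects onto the second cohomology of this bundle. We may therefore take $\mu=0$ on it. Now subtract $d(\chi\mu)$, where $\chi$ is supported in $V_4\times V_4$ and equals $1$ on $V_3\times V_3$.

For (b), extend the $a_i$ to closed forms on $V_1$, and fix $x_0\in V$. Put $\Pi\beta=\beta|_{\{x_0\}}+\sum(\int_{S_i}\beta)a_i$. This chain map induces the identity on $H^*(V_1)$. So, for instance by Hodge theory, there is a continuous operator $K$ on $\Omega^*(V_1)$ with $dK+Kd=1-\Pi$. Apply $K$ in the first variable. Over $V_1\times(X\setminus V_2)$, the form $d\kappa^q=Q_1^*\tau$ has degree zero in that variable, so $\kappa^q-dK\kappa^q=\Pi\kappa^q$. Subtract $d(\chi K\kappa^q)$, where $\chi$ is a function of the first variable, supported in $V_1$ and equal to $1$ on $V$. This preserves (a). Then do the same in the second variable, which changes nothing over $V\times(X\setminus V_2)$.

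\smallskip\noindent\emph{Step 2: the other pieces.}
Choose $\delta'<\delta$ with $F(N_{\delta'})\subset N_\delta$. For small $\rho$, the form $F^*\tau-\tau$ has compact support in the part of $N_{\delta'}$ over $\inte V_1$. That disk bundle has $H^4_c=0$, so $F^*\tau-\tau=d\kappa^f$ with $\kappa^f$ compactly supported in it. On the third piece, use $\kappa^f$ plus the time reversal of $F^*\kappa^{\rm I}$.

For the second piece, put $\mu'=\sum m_i\theta_i+\iota^*\sum m_i\theta'_i$. By (a) and (b), the closed form
\[
F^*\kappa^q+\kappa^f-\kappa^q-d\mu'_1
\]
is supported over $V_2\times V_2$ and is a multiple of $e_V$. We have $H^3_c(\inte V_3\times\inte V_3)=H_5(V\times V)=0$. So this form equals $d\mu''$, where $\mu''$ is a multiple of $e_V$ supported over $V_3\times V_3$. On the second piece, use $\kappa^q+d(\mu'+s\mu'')$.

The three pieces form a propagator $\kappa$ that is a multiple of $e$ over $O_\rho$. Hence $\lambda=0$, and the last term of \eqref{eq_Xi} vanishes.

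\smallskip\noindent\emph{Step 3: localization.}
Since $\kappa^f\cdot F^*\kappa^{\rm I}=0$, the first and third pieces contribute opposite amounts to $\Theta$. On the second piece, $\kappa^2=0$ over $V_3\times V_3$. Where $\mu'$ and $\mu''$ vanish, $\Xi$ is a $9$--form pulled back from $X^2$, so it is zero. There remain the region $V\times(X\setminus V_3)$ and its image under $\iota$.

On the first region, $\kappa=\theta_*+\sum\hat a_i\theta_i$. Only terms of degree $5$ along $V\times I$ contribute. Along $V\times I$, the form $H^*\omega$ has degree $0$ and $\kappa^2$ has degree at most $4$, so the term containing $\omega$ vanishes. What is left of $\kappa^3$ are the terms containing $\hat a_0\hat a_i\hat a_j$ with $i,j\in\{1,2\}$. By (a), their integrals in the second variable are
\begin{equation}\label{eq_triple}
\int_{X\setminus V_3}\phi(\theta_0\theta_i\theta_j)=\sum_{k,l\in\pi}\phi(1,k,l)\int_{\wt X}\theta_0\wedge k_*\theta_i\wedge l_*\theta_j.
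\end{equation}

\smallskip\noindent\emph{Step 4: a triple linking number.}
Let $1,k,l$ be distinct, and put $\beta=k_*\theta_i\wedge l_*\theta_j$. By (a), $\beta$ is closed and vanishes on $\wt V$. Every class in $H_2(\wt X;\bZ)$ is represented by a sphere missing the lifts of $D$. On such a sphere both factors of $\beta$ are closed $1$--forms, hence exact. So $\beta=d\nu$ on $\wt X$, and
\[
\int\theta_0\wedge\beta=\pm\int d\theta_0\wedge\nu=\pm\int_{\wt S_0}\nu=\pm\int_{\wt\Sigma}\beta,
\]
where $\wt\Sigma$ is the lift bounded by $\wt S_0$. On $\wt\Sigma$, the two factors of $\beta$ are closed and vanish near the boundary. So the last integral is the determinant of their periods on the two meridians, and these periods are linking numbers. The determinant is $\pm1$ if $\{k\wt S_i,l\wt S_j\}=\{g_1\wt S_1,g_2\wt S_2\}$, and it is zero otherwise.

Thus \eqref{eq_triple} is $\pm\phi(T)$ for $i\ne j$, and zero for $i=j$. By Lemma \ref{lem_model}(1), the first region contributes $\pm c\,\phi(T)$, with a sign independent of $\tau$ and $\kappa$. The involution $\iota$ preserves $\phi$ and the orientation of $X^2$, and it takes Thom forms to Thom forms because $\dim X$ is even. So the same computation for $\iota^*\kappa$ shows that the second region contributes the same amount.
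\end{proof}

\part{The case of $I\times Y$}

\section{Level-preserving paths}

Attach a cylindrical end to $Y$, keeping the name $Y$, and give $X=\bR\times Y$ the product metric. Then $P=\bR^2\times P_Y$, where $P_Y=(\wt Y\times\wt Y)/\pi$. Let $r,r'$ be the coordinates of $\bR^2$. Let $\tau_Y$ be a Thom $3$--form of the diagonal in $P_Y$, supported within distance $\rho/2$. Let $\alpha=dA$, where $A$ is a function of $r-r'$ that passes from $0$ to $1$ within $|r-r'|<\rho/2$. With the appropriate orientation, $\tau=\alpha\,\tau_Y$ is a $\rho$--thin Thom form.

For any weight $\phi$, the form $\omega=\phi(A\tau_Y\,\cdot)$ satisfies \eqref{eq_prim}. So \emph{every weight is admissible}. We use these choices of $\tau$ and $\omega$. A map is \emph{level-preserving} if it preserves the $\bR$--coordinate.

\begin{Lemma}\label{lem_level}
If $h$ is a path of level-preserving maps, then $\Theta(h,\kappa)=0$ for every propagator $\kappa$.
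\end{Lemma}

\begin{proof}
If $\kappa$ is divisible by $\alpha$, then $\kappa^2=0$ and $\tau\xi\kappa=0$, so $\Xi=0$. We reduce to this case.

Let $S=\{|r-r'|\le\rho/2\}\subset P$. Multiplication by $\alpha$ induces isomorphisms $H_c^{*-1}(S)\to H_c^*(P)$. All forms introduced below have compact support. The form $\gamma=H^*\tau_Y-\tau_Y$ on $S\times I$ is closed, and $H^*\tau-\tau=\alpha\gamma$. Hence $\kappa=-\alpha\,\cI\gamma+d\mu$ for some $\mu$ with $\mu_0=0$.

The form $\gamma_1$ is supported in $S\cap N_1$, and $H^3_c(S\cap N_1)\cong H^0_c(X)=0$. So $\gamma_1=d\eta$ with $\eta$ supported there. Then $\kappa_1+\alpha\eta$ is closed and thin. As $H^3_c(N_1)=0$, it equals $d\nu$ with $\nu$ thin. Now
\[
d(\mu_1-\nu)=\alpha\big((\cI\gamma)_1-\eta\big),
\]
and the form $(\cI\gamma)_1-\eta$ is closed on $S$. The isomorphisms above imply that $\mu_1-\nu=\alpha\beta+d\beta'$ for some $\beta,\beta'$. The form $\mu-s\alpha\beta-d(s\beta')$ restricts to $0$ at $s=0$ and to $\nu$ at $s=1$. By Lemma \ref{lem_inv}(2), we may replace $\kappa$ by $-\alpha\,\cI\gamma+d(s\alpha\beta)$, which is divisible by $\alpha$.
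\end{proof}

\begin{proof}[Proof of the rank bound in Theorem \ref{thmA}]
Choose a basis of $\cA(\pi)$ consisting of triples $T_n$, and construct the $f_{T_n}$ inside the original compact manifold $I\times Y$. Suppose a finite product $f=\prod f_{T_n}^{c_n}$ is trivial in $\pi_0\Homeo(I\times Y,I\times\partial Y)$. Let $h$ be the concatenation of the paths given by Proposition \ref{prop_value}.

Let $f_u$ be an isotopy from $f$ to the identity. Its restrictions to the two ends of $I\times Y$ are loops $b^0_u,b^1_u$ of homeomorphisms of $Y$. Extend $f_u$ to $X$ by using $b^0_{\max(u-r,0)}$ at level $-r$ and $b^1_{\max(u-r,0)}$ at level $1+r$, for $r\ge0$. This is a compactly supported isotopy from $f$ to a level-preserving homeomorphism. Append it to $h$, and then deform the $\bR$--coordinates of all the maps linearly to the projection. Smoothing this homotopy shows that $h$ is homotopic to a path of level-preserving maps, because narrowness is an open condition.

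Now take $\rho$ small. By Proposition \ref{prop_value} and Lemma \ref{lem_concat}, $h$ has a propagator with $\Theta=\sum\pm2c_n\phi(T_n)$. By Lemmas \ref{lem_inv}(1) and \ref{lem_level}, this sum is zero for every weight $\phi$. Hence all $c_n$ vanish.
\end{proof}

\section{The dimension of $\cA(\pi)$}

Call the maps $x\mapsto ax^{\pm1}b$ of $\pi$ \emph{symmetries}. If no symmetry induces an odd permutation of a triple of distinct elements, then there is a weight that equals $1$ on the triple and is supported on its orbit under symmetries and permutations. A symmetry takes the \emph{difference} $x^{-1}y$ to a conjugate of $(x^{-1}y)^{\pm1}$. If $x$ and $y$ commute, it takes it to $b^{-1}(x^{-1}y)^{\pm1}b$. We call a weight \emph{cyclic} if it is supported on triples whose differences generate an infinite cyclic group.

\begin{Lemma}\label{lem_cyclic}
Let $t\in\pi$ have infinite order, and let $T_n=(1,t,t^n)$. There are cyclic weights $\phi_n$ with $\phi_n(T_m)=\delta_{nm}$ for $n,m\ge3$.
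\end{Lemma}

\begin{proof}
Suppose a symmetry takes $T_n$ to a permutation of $T_m$. The differences of both triples generate $\langle t\rangle$, so $b^{-1}tb=t^{\pm1}$. The symmetry therefore preserves the distances $1$, $n-1$, $n$ between the exponents. These are distinct, so $m=n$ and the permutation is trivial.
\end{proof}

\begin{Lemma}\label{lem_finite}
If $\pi=\pi_1(Y)$ is finite and $|\pi|\ge6$, then $\cA(\pi)\ne0$.
\end{Lemma}

\begin{proof}
The boundary of $Y$ consists of spheres. After filling them in, we see that $\pi$ acts freely on a homotopy $3$--sphere. So its Sylow subgroups are cyclic or generalized quaternion, and it has at most one involution \cite{Mil}.

Suppose some $t$ has order $n\ge6$. A symmetry permuting $(1,t,t^3)$ multiplies the differences of the exponents by a unit $v$ modulo $n$. Exchanging the exponents $0,1$ forces $v=-1$ and $n\mid5$. Exchanging $0,3$ forces $v=-2$ and $n\mid3$. Exchanging $1,3$ forces $v=3$ and $n=8$, and then $b^{-1}tb=t^{\pm3}$. In that case, replacing $b$ by an odd power makes $\langle t,b\rangle$ a $2$--group that is neither cyclic nor generalized quaternion. So no transposition occurs, and $(1,t,t^3)\ne0$ in $\cA(\pi)$.

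Now suppose all elements have order at most $5$. If $|\pi|$ were odd, it would divide $15$, so $\pi$ would be $\bZ/15$, a contradiction. So $\pi$ has a central involution, and it must be a $2$--group. Hence $\pi=Q_8$. The differences of $(1,i,j)$ lie in the three classes $\{\pm i\},\{\pm j\},\{\pm k\}$, so no symmetry permutes this triple non-trivially.
\end{proof}

By the prime decomposition and sphere theorems, $\pi_1(Y)$ is a free product of finite groups and torsion-free groups. So if it is infinite, it has an element of infinite order. Lemmas \ref{lem_cyclic} and \ref{lem_finite} therefore complete the proof of Theorem \ref{thmA}.

\part{The case when $X$ is aspherical}

\section{Admissibility of cyclic weights}

Let $X$ be as in Part 1, and assume that it is aspherical. Then $\pi$ is torsion-free. This section proves the following result.

\begin{Proposition}\label{prop_adm}
Every cyclic weight $\phi$ is admissible.
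\end{Proposition}

\subsection{The obstruction as a trace}
Consider the covering space of $X^2$ whose fibers are the ordered pairs of distinct points in the fibers of $P$. A $(\Lambda^2L)^*$--valued form is a form on this space that is odd under exchanging the pair. The component containing the pair $(1,g)$ is $W=(\wt X\times\wt X)/C$, where $C$ is the centralizer of $g$, acting diagonally.

For $k\in\pi$, let $\Delta_k\subset W$ be the image of $\{(x,kx)\}$, and let $B_k$ be the image of $\{(x,y):d(kx,y)\le1\}$. These depend only on the $C$--conjugacy class $[k]$, and the tubes $B_k$ of different classes are disjoint. On $W$, the form $\phi(\tau\,\cdot)$ is $\sum_{[k]}\phi(k,1,g)\tau_k$, where $\tau_k$ is a Thom form of $\Delta_k$ supported in $B_k$.

It suffices to find, on each such $W$, a primitive of this form that vanishes on $B_1\cup B_g$; antisymmetrizing then gives $\omega$. By de Rham's theorem, we must show that
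\begin{equation}\label{eq_obs}
\sum_{[k]}\phi(k,1,g)\,\zeta(k)=0,\qquad\zeta(k)=z\cdot\Delta_k,
\end{equation}
for each $z\in H_4(W,B_1\cup B_g;\bZ)$. Since $\phi$ is cyclic, only elements $k\in C\setminus\{1,g\}$ contribute.

Let $M=\wt X/C$. Since $\wt X$ is contractible, $B_g\to W$ is a homotopy equivalence. So the boundary map gives
\begin{equation}\label{eq_H4}
H_4(W,B_1\cup B_g;\bZ)\cong H_3(B_1;\bZ)\cong H^1_c(M;\bZ).
\end{equation}
Triangulate $M$ by simplices of diameter less than $1/4$. The simplicial chain complex $E$ of $\wt X$ is a free $\bZ[C]$--resolution of $\bZ$; choose one simplex from each orbit as a basis. Call a $\bZ[C]$--linear operator on $E$ \emph{finite} if it kills all but finitely many basis elements.

A finite operator $A$ of degree $j$ defines a $(4+j)$--chain $[A]=\sum_\sigma\pm\sigma^*\times A\sigma$ in $W$, where $\sigma$ runs over the basis and $\sigma^*$ is the dual cell. With the signs of the classical Lefschetz formula, $\partial[A]=\pm[\partial A-(-1)^jA\partial]$. For $k\in C$ and simplices $\sigma,\sigma'$ of equal dimension, $\sigma^*\times\sigma'$ meets the graph of $k$ exactly when $\sigma'=k\sigma$. So for $j=0$, the number $[A]\cdot\Delta_k$ is, up to a universal sign, the total coefficient of the conjugates of $k$ in
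\[
\str A=\sum_\sigma(-1)^{\dim\sigma}A_{\sigma\sigma}.
\]

Represent the image of $z$ under \eqref{eq_H4} by a finitely supported cocycle. Its lift is the coboundary of an integer function $u$ on the vertices of $\wt X$. We have $u(cv)=u(v)+\chi(c)$ for a homomorphism $\chi:C\to\bZ$. Let $U$ be the additive operator on $E$ that multiplies each simplex by the maximum of $u$ on its vertices. Then
\begin{equation}\label{eq_leib}
U(rm)=rU(m)+\vartheta(r)m\qquad(r\in\bZ[C],\ m\in E),
\end{equation}
where $\vartheta$ is the derivation with $\vartheta(c)=\chi(c)c$ for $c\in C$.

The operator $b=\partial U-U\partial$ is $\bZ[C]$--linear and finite, and it anticommutes with $\partial$. The cycle $[b]$ lies in $B_1$. Under the first projection to $M$, only the terms in which $\sigma$ is an edge survive, and they form the cycle dual to the chosen cocycle, up to sign.

Since $g$ is central in $C$ and $E$ is a resolution, there is a $\bZ[C]$--linear $D$ with $\partial D+D\partial=1-g$. Put $A=Db$. Then $\partial A-A\partial=b-gb$, and $[gb]$ lies in $B_g$. By \eqref{eq_H4}, $[A]$ represents $\pm z$. We may therefore take $\zeta(k)$ to be the coefficient of $[k]$ in $\str A$, and this defines $\zeta(k)$ for all $k\in C$.

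\subsection{A congruence}
\begin{Lemma}\label{lem_cong}
Suppose $t^n=g$ with $n\ge1$, and put $c_j=\sum_{i\ge0}\zeta(t^{j-in})$. Then $c_{pj}\equiv c_j\pmod p$ for all $j\in\bZ$ and all odd primes $p\nmid n$.
\end{Lemma}

Distinct powers of $t$ are not conjugate in $C$, because their $n$th powers are distinct and central. So $j\mapsto\zeta(t^j)$ has finite support, and the sums are finite.

\begin{proof}
Let $R=\bF_p[C][(1-g)^{-1}]$, and extend scalars in $E$ to $R$. Both $\vartheta$ and $U$ extend by the quotient rule, and \eqref{eq_leib} persists. In characteristic $p$, the map $\vartheta^p$ is a derivation. It agrees with $\vartheta$ on $C$, so $\vartheta^p=\vartheta$. Hence $U^p-U$ is $R$--linear, and it vanishes on the basis. Thus $U^p=U$.

The operator $K=(1-g)^{-1}D$ is a contraction of $E$. Put $x=Kb=(1-g)^{-1}A$. Then $U-x$ commutes with $\partial$. By Jacobson's formula \cite[V.7]{Jac},
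\[
y:=(U-x)^p-(U-x)=x-x^p+\Lambda,
\]
where $\Lambda$ is a linear combination of iterated commutators of length $p$ in $U$ and $x$. Commutation with $U$ preserves finite $R$--linear operators. So $\Lambda=[U,w]+[x,w']$ with $w,w'$ finite, and $y$ is a finite chain map.

Take supertraces in $R/[R,R]$. Since $y=\partial(Ky)+(Ky)\partial$, we have $\str y=0$. Also $\str[x,w']=0$, and \eqref{eq_leib} gives $\str[U,w]=\vartheta(\str w)$. Recall that the $p$th power is a well-defined additive map on $R/[R,R]$ and commutes with traces of matrices. Therefore
\begin{equation}\label{eq_frob}
(\str x)^p-\str x=\vartheta(\str w).
\end{equation}

For a power $k$ of $t$, define $\varepsilon_k:R/[R,R]\to\bF_p$ by expanding $(1-g)^{-1}=\sum_{i\ge0}g^i$ and adding the coefficients of the conjugates of $k$. The sum is finite, since $g^ik$ is not conjugate to $k$ for $i\ne0$. We have $\varepsilon_k\circ\vartheta=\chi(k)\varepsilon_k$. Let $k=t^j$ and apply $\varepsilon_{k^p}$ to \eqref{eq_frob}. The right side gives zero, and $\str x$ gives $c_{pj}$. Finally,
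\[
(\str x)^p=\sum_{[c]}\sum_{i\ge0}\zeta(c)\,(g^ic)^p.
\]
If $v\in C$ and $v^p=k^p$, then $(v^nk^{-n})^p=1$, because $k^n$ is central. As $C$ is torsion-free, $v^n=k^n$, and as $p\nmid n$, we get $v=k$. So $(g^ic)^p$ is conjugate to $k^p$ exactly when $g^ic$ is conjugate to $k$. Hence $\varepsilon_{k^p}((\str x)^p)=c_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_adm}]
In the notation of Lemma \ref{lem_cong}, $c_j=0$ for $j\ll0$, and $c_j=\bar c(j)$ for $j\gg0$, where $\bar c$ is a function on $\bZ/n$. Letting $p\to\infty$ shows that $c_j=0$ for all $j<0$. Using large primes $p\equiv\pm1\pmod n$, which exist by Dirichlet's theorem, we get $c_j=\bar c(j)=\bar c(-j)$ for all $j>0$.

So $\zeta(t^j)=c_j-c_{j-n}$ vanishes for $j<0$ and for $j>n$, and it equals $\bar c(j)$ for $0<j<n$. In particular, $\zeta(t^j)=\zeta(t^{n-j})$ for $j\ne0,n$.

If $\phi(k,1,g)\ne0$, apply this to a generator $t$ of $\langle k,g\rangle$. It gives $\zeta(gk^{-1})=\zeta(k)$. On the other hand, the symmetry $x\mapsto gx^{-1}$ gives $\phi(gk^{-1},1,g)=-\phi(k,1,g)$. So the involution $[k]\mapsto[gk^{-1}]$ reverses the sign of the sum in \eqref{eq_obs}, and the sum is zero.
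\end{proof}

\section{A nilpotent quotient of the Torelli group}

Let $X$ be as in Theorem \ref{thmB}. We apply the previous sections after attaching a cylindrical end. Choose $t\ne1$ in $\pi$. It has infinite order, so Lemma \ref{lem_cyclic} gives triples $T_n$ and weights $\phi_n$ for $n\ge3$. These weights are admissible by Proposition \ref{prop_adm}.

Choose Thom forms with $\tau_{m+1}=\tau_m+d\eta_m$, where $\tau_m$ and $\eta_m$ are $\frac1m$--thin. For each $\phi=\phi_n$, choose primitives with $\omega_{m+1}=\omega_m+\phi(\eta_m\,\cdot)$.

\begin{Lemma}\label{lem_unique}
For large $m$, a given path $h$ has a propagator with respect to $\tau_m$. The values of $\lambda$ and $\Theta$ depend neither on the propagator nor on $m$.
\end{Lemma}

\begin{proof}
Since $X$ is aspherical, $N_1\to P$ is a homotopy equivalence. By Poincar\'e duality, $H^*_c(N_1)\to H^*_c(P)$ is an isomorphism. So among compactly supported forms, a form with thin differential is the sum of a thin form and an exact form.

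Applied to $(\cI H^*\tau_m)_1$, this gives a propagator $\cI H^*\tau_m+d(s\nu)$. Two propagators differ by $d\mu$, where $\mu_0=0$ and $d\mu_1$ is thin. After subtracting a form $d(s\beta)$ from $\mu$, we may assume that $\mu_1$ is thin. Then Lemma \ref{lem_inv}(2) applies.

If $\kappa$ is a propagator for $\tau_m$, then $\kappa+H^*\eta_m-\eta_m$ is one for $\tau_{m+1}$, with the same $\lambda$. Replacing $(\kappa,\omega_m)$ by $(\kappa+H^*\eta_m,\omega_{m+1})$ changes the first two terms of \eqref{eq_Xi} by the opposite amounts $\pm\frac12\phi(H^*\eta_m\,\kappa^2)$, and it does not change the third. By \eqref{eq_change}, subtracting $\eta_m$ and replacing $\tau_m$ by $\tau_{m+1}$ in the third term preserves the integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\Map_\partial(X)$ be the space of self-maps of the compact manifold $X$ that fix the boundary. Let $G=\pi_1(\Map_\partial(X),\Homeo_\partial(X))$ be the set of homotopy classes of continuous paths from the identity to a homeomorphism. It is a group under $*$, and $h\mapsto h_1^{-1}$ is a surjective homomorphism $G\to\cT^{\rm top}(X)$. The kernel $G_0$ is a quotient of $\pi_1(\Map_\partial(X),\id)$. Since $X$ is aspherical, the latter group is the center of $\pi$ if $X$ is closed, and is trivial otherwise. So $G_0$ is abelian of rank at most $4$.

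Close smooth approximations of a representative of an element of $G$ are paths in the sense of Part 1, and their homotopy class depends only on the element. By Lemmas \ref{lem_inv} and \ref{lem_unique}, we obtain a map
\[
\Phi=\big(\lambda,(\Theta_n)_{n\ge3}\big):G\longrightarrow\mathcal N=H^2_c(X;L/\bR e)\times\prod_{n\ge3}\bR,
\]
where $\Theta_n$ is the invariant for $\phi_n$. The bilinear forms $\mathcal B_{\phi_n}$ make $\mathcal N$ a nilpotent group of class at most two. Given two continuous paths, first choose $\delta,\delta'$ so that the inclusions in Lemma \ref{lem_concat} hold with room to spare. Sufficiently close approximations then satisfy all the hypotheses of that lemma. So $\Phi$ is a homomorphism, and it induces
\[
\overline\Phi:\cT^{\rm top}(X)\longrightarrow\Phi(G)/\Phi(G_0).
\]

By Proposition \ref{prop_value}, the paths ending at the $f_{T_n}$ map to linearly independent elements of the central subgroup $\prod\bR$. Since $\Phi(G_0)$ has finite rank, the relations among the elements $\overline\Phi(f_{T_n})$ form a subgroup of $\bigoplus\bZ$ of finite rank. Such a subgroup involves only finitely many indices. After discarding these, the commuting diffeomorphisms $f_{T_n}$ generate a free abelian group of infinite rank that injects into $\Phi(G)/\Phi(G_0)$. This proves (1).

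Each group $\Gamma$ in (2) contains the classes of the $f_{T_n}$ and maps to $\cT^{\rm top}(X)$. So it has a nilpotent quotient $\Gamma'$ of class at most two that contains a free abelian group of infinite rank. The commutator subgroup of $\Gamma'$ is a quotient of $\Lambda^2H_1(\Gamma';\bZ)$. If $H_1(\Gamma;\bQ)$ were finite dimensional, both the abelianization and the commutator subgroup of $\Gamma'$ would have finite rank, which is impossible. This proves (2).
\end{proof}

\end{document}
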